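\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{case}{Case}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\area}{\mathcal{A}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Toroidal and Seifert fibered slopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a compact orientable 3-manifold with torus boundary whose interior is hyperbolic of finite volume. We prove the conjecture of C.~Gordon that a toroidal and a Seifert fibered Dehn filling of $M$ are at distance at most $5$, unless $M$ is the exterior of the figure-eight knot. Boyer, Gordon and Zhang had reduced the conjecture to bundles and semi-bundles whose fiber is a torus with at least three punctures, and we settle these cases. It follows that Gordon's conjectured bound on the distance between two exceptional slopes can fail only if both fillings are atoroidal small Seifert spaces.
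\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $M$ be a \emph{hyperbolic knot manifold}, that is, a compact, connected, orientable 3-manifold with torus boundary whose interior has a complete hyperbolic metric of finite volume. For slopes $\alpha,\beta$ on $\partial M$ we write $M(\alpha),M(\beta)$ for the Dehn fillings and $\Delta=\Delta(\alpha,\beta)$ for the distance. A slope is \emph{exceptional} if its filling is not hyperbolic. Such a filling is reducible, toroidal, or \emph{small Seifert}, the last meaning that it is Seifert fibered over the sphere with at most three singular fibers.

Gordon \cite{gordon} showed that exactly four hyperbolic knot manifolds have two toroidal slopes with $\Delta\geq 6$. They are fillings of the Whitehead link exterior, one of them is the figure-eight knot exterior, and we call them \emph{Gordon's manifolds}. He conjectured \cite[Conjecture 3.4]{survey} that no other $M$ has two exceptional slopes with $\Delta\geq 6$. The following theorem proves the toroidal and Seifert case of this conjecture, in the form stated in \cite[Conjecture 1.1]{bgz4}.

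\begin{thm}\label{main}
Let $M$ be a hyperbolic knot manifold such that $M(\alpha)$ is Seifert fibered and $M(\beta)$ is toroidal. If $\Delta(\alpha,\beta)\geq 6$ then $M$ is the exterior of the figure-eight knot.
\end{thm}

The theorem is sharp, since infinitely many $M$ have such a pair of slopes with $\Delta=5$ \cite[\S 2]{bgz4}. Our argument also covers the remaining fillings that are connected sums, and we obtain the following.

\begin{cor}\label{maincor}
Let $\alpha,\beta$ be exceptional slopes of a hyperbolic knot manifold $M$ with $\Delta(\alpha,\beta)\geq 6$. Then either $M$ is one of Gordon's four manifolds, or $M(\alpha)$ and $M(\beta)$ are both atoroidal and small Seifert.
\end{cor}

We do not settle the case of two atoroidal small Seifert fillings. For arbitrary exceptional slopes, Lackenby and Meyerhoff \cite{lm} proved that $\Delta\leq 8$. Agol \cite{agol2} proved that $\Delta\geq 6$ occurs for only finitely many $M$, without identifying them, and Dunfield \cite{dunfield} verified the conjecture for manifolds with at most nine ideal tetrahedra.

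Theorem~\ref{main} is the goal of a series of papers by Boyer, Gordon and Zhang \cite{bgz2,bgz3,bgz4}. They prove it unless $\beta$ is the slope of a punctured torus $F$ with $m\geq3$ boundary components which is a fiber, or a \emph{semi-fiber} (it splits $M$ into two twisted $I$-bundles). Their main tool is a bound on the length of essential homotopies of subsurfaces of $F$, and for fibers and semi-fibers there is no such bound.

We first use finite covers and Reidemeister torsion to reduce to the case where $M(\beta)$ is a flat torus bundle with monodromy of order $3$, $4$ or $6$. Torsion has been applied to Seifert surgeries before, for instance by Kadokami \cite{kadokami}. For $\Delta=6$ we intersect $F$ with a genus two Heegaard surface of $M(\alpha)$. The key estimate here is a bound on the number of parallel edges. It comes from the description by Valdez-S\'anchez \cite[\S\S 3.2--3.3]{valdez} of families of $m+1$ parallel negative edges, which builds on \cite{gordonlith,tera}. We also adapt the twisting argument of Casson and Gordon (see the appendix of \cite{ms}). For $\Delta\geq 7$ the cusp of $M$ is small, and we compare the Alexander polynomial of $M$ with the short relation supplied by the computer-assisted theorem of Gabai, Haraway, Meyerhoff, N.~Thurston and Yarmola \cite{ghmty}. Our own arguments need no computer.

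Section~\ref{prelim} collects known results and fixes notation. The reduction to flat fillings is in Section~\ref{flat}. Section~\ref{edge} treats the graphs of intersection, and Section~\ref{six} completes the case $\Delta=6$. Section~\ref{seven} treats the cases $\Delta\geq7$ and ends with the proofs of Theorem~\ref{main} and Corollary~\ref{maincor}.

\section{Preliminaries}\label{prelim}

We write $\Lambda=\pi_1(\partial M)=H_1(\partial M)$ and represent slopes by primitive elements of $\Lambda$. The \emph{magic manifold} is the exterior of the $(2,2,2)$ pretzel link. The results we quote most often are the following.

\begin{lem}\label{known}
Let $\alpha,\beta$ be slopes on a hyperbolic knot manifold $M$.
\begin{enumerate}
\item[(a)] (\cite{bgz1,bgz2,bgz3,bgz4}; see \cite[\S1]{bgz4}.) If $(M,\alpha,\beta)$ is a counterexample to Theorem~\ref{main}, then $b_1(M)=1$, and $M(\alpha)$ is Seifert fibered over an orbifold $S^2(a_1,a_2,a_3)$ with all $a_i\geq2$ and not of the form $S^2(2,2,n)$. Moreover, $\beta$ is the slope of a punctured torus which is a fiber with at least $3$, or a semi-fiber with at least $4$, boundary components.
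\item[(b)] (\cite[Appendix A]{mp}.) If $M$ is a filling of the magic manifold and $\alpha,\beta$ are exceptional with $\Delta\geq 6$, then $M$ is one of Gordon's manifolds.
\item[(c)] (\cite{wu}, \cite[Theorem 2.4.3]{cgls}.) If $\Delta\geq2$ and a closed essential surface $S\subset M$ compresses in both $M(\alpha)$ and $M(\beta)$, then an embedded annulus joins $S$ to a slope on $\partial M$ at distance $1$ from both $\alpha$ and $\beta$.
\item[(d)] (\cite[Theorem 1.7]{bgz1}.) If $M(\alpha)$ is Seifert fibered over a hyperbolic orbifold which is a sphere with four cone points, and $\Delta\geq2$, then some closed essential surface in $M$ remains incompressible in $M(\beta)$.\qed
\end{enumerate}
\end{lem}

\subsection{Seifert fibered spaces}

Let $Y$ be Seifert fibered over $B=S^2(a_1,\dots,a_r)$. Then
\[
\pi_1(Y)=\langle c_1,\dots,c_r,f \mid f\text{ central},\ c_i^{a_i}f^{b_i}=1,\ c_1\cdots c_r=1\rangle,
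\]
where $\gcd(a_i,b_i)=1$, and $\pi_1(B)=\pi_1(Y)/\langle f\rangle$. We normalize Reidemeister torsion so that a circle with holonomy $z$ has torsion $(z-1)^{-1}$. The next lemma is standard; see \cite{turaev} for the gluing formula used in (b).

\begin{lem}\label{seif}
Let $\chi:\pi_1(Y)\to S^1$ be a nontrivial character.
\begin{enumerate}
\item[(a)] If $\chi(f)=1$ and exactly $n$ of the $\chi(c_i)$ differ from $1$, then $H_1(Y;\C_\chi)$ has dimension $n-2$.
\item[(b)] If $\chi(f)\neq1$ then $H_*(Y;\C_\chi)=0$. If also $r=3$, then $|\tau(Y,\chi)|\geq|\chi(f)-1|/8$.
\end{enumerate}
\end{lem}

\begin{proof}
In (a) the group is $H_1(B;\C_\chi)$, which is the twisted homology of an $n$-punctured sphere. In (b), decompose $Y$ into the product of a planar surface with $S^1$ and neighborhoods of the singular fibers $k_i$. All pieces and gluing tori are acyclic, and for $r=3$ we get $|\tau|=|\chi(f)-1|/\prod_i|\chi(k_i)-1|$.
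\end{proof}

\subsection{Punctured torus bundles}\label{bundles}

Except in \S\ref{semi} and \S\ref{proofs}, we make the following assumptions, and our aim is to reach a contradiction.

\begin{quote}
$M$ is a hyperbolic knot manifold with $b_1(M)=1$. It fibers over the circle with fiber a punctured torus $F$, which has $m\geq3$ boundary components of slope $\beta$. The filling $Y=M(\alpha)$ is Seifert fibered over $B=S^2(a_1,a_2,a_3)$ with all $a_i\geq 2$, and $\Delta\geq6$.
\end{quote}

Let $K\subset Y$ be the core of the filling, $\phi$ the monodromy, and $\omega:\pi_1(M)\to\Z$ the class of the fibration. The map $\phi$ is pseudo-Anosov and permutes the components of $\partial F$ cyclically. Thus $\omega(\Lambda)=m\Z$, and the kernel of $\Lambda\to H_1(M)$ is generated by $m\beta$. We set $N=m\Delta\geq18$, so that $\omega$ induces a surjection $\pi_1(Y)\to\Z/N$. If $\phi_*$ is the action of $\phi$ on the homology $\Z^2$ of the closed torus $\widehat F$, the Alexander polynomial of $M$ is
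\[
p_M(t)=(1+t+\dots+t^{m-1})\,(t^2-(\operatorname{tr}\phi_*)\,t+1).
\]
Since $b_1(Y)=0$, the Euler number of $Y$ is nonzero. So no finite cover of $Y$ contains a closed orientable incompressible surface of genus at least $2$.

\begin{lem}\label{fiber}
If $N'$ divides $N$ and $N'\geq N/2$, then $\omega(f)\not\equiv0\pmod{N'}$.
\end{lem}

\begin{proof}
Suppose otherwise, and let $\chi=\zeta^{\omega}$ for a primitive $N'$-th root of unity $\zeta$. As $N'\geq3m\geq9$ we have $p_M(\zeta)\neq0$, so $H_1(M;\C_\chi)$ and its quotient $H_1(Y;\C_\chi)$ vanish. By Lemma~\ref{seif}(a) we may assume $\chi(c_1)=1$. The $N'$-fold cyclic cover of $B$ is then a sphere with $N'$ cone points of order $a_1$, so its group needs at least $N'-1\geq 3m-1$ generators. But this group is a quotient of the group of the $N'$-fold cyclic cover of $M$, which has $m+2$ generators.
\end{proof}

\section{Reduction to flat fillings}\label{flat}

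\subsection{Semi-fibers}\label{semi}

\begin{prop}\label{semiprop}
Let $F$ be a semi-fiber in $M$ of genus $0$ or $1$, with $2n\geq4$ boundary components of slope $\beta$. If $Y=M(\alpha)$ is small Seifert and $\Delta\geq6$, then its base orbifold $B$ is $S^2(2,2,a)$ with $a\geq6$.
\end{prop}

\begin{proof}
The quotient $\pi_1(M)/\pi_1(F)$ is infinite dihedral. Let $t$ generate its translation subgroup. Then $\beta$ maps to $1$ and a slope dual to $\beta$ maps to $t^{\pm n}$. So the quotient of $\pi_1(Y)$ by the image of $\pi_1(F)$ is dihedral of order $2n\Delta$. After killing the central element $f$, we get a surjection from $\pi_1(B)$ to a dihedral group of order $2q$, with $q\geq n\Delta/2\geq3n$, whose kernel is the image of $\pi_1(F)$.

Two of the generators $c_i$, say $c_1$ and $c_2$, must map to reflections, and $c_3$ maps to a rotation of order $q$. Hence $a_1,a_2$ are even and $a_3\geq q$. The corresponding cover $\widetilde B$ is a sphere with $q$ cone points of order $a_1/2$, which are permuted cyclically by $t$. Suppose a prime $p$ divides $a_1/2$. Killing the other cone points gives surjections of $\F_p[t]$-modules
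\[
H_1(F;\F_p)\to H_1(\pi_1(\widetilde B);\F_p)\to\F_p[t]/(1+t+\dots+t^{q-1}).
\]
Now $t^n-1$ annihilates the classes of the components of $\partial F$, and these span a submodule of codimension at most $2$. So a monic polynomial of degree $n+2$ annihilates $H_1(F;\F_p)$. This gives $3n-1\leq q-1\leq n+2$, which is false. Therefore $a_1=2$, and in the same way $a_2=2$.
\end{proof}

\subsection{The monodromy}

We return to the assumptions of \S\ref{bundles}.

\begin{prop}\label{order}
The map $\phi_*$ has order $3$, $4$ or $6$.
\end{prop}

\begin{proof}
We must show that $|\operatorname{tr}\phi_*|\leq1$. The trace is not $2$ because $b_1(M)=1$.

Suppose $|\operatorname{tr}\phi_*|\geq3$, and let $L>2$ be the spectral radius of $\phi_*$. Set $\nu=(\phi_*^N-1)/(\phi_*^m-1)$ and $A=\Z^2/\nu\Z^2$. In $\pi_1(M(\beta))=\Z^2\rtimes\Z$ the slope $\alpha$ has the form $(v,m)^\Delta=(\nu v,N)$, so $\pi_1(Y)$ maps onto $A\rtimes\Z/N$. Since $f$ is central, $\phi_*^e$ acts trivially on $A$ for $e=\gcd(\omega(f),N)$, and $e\leq N/2$ by Lemma~\ref{fiber}. Hence $|\det\nu|\leq|\det(\phi_*^e-1)|$, which gives
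\[
L^N-2\leq(L^m+3)(L^{N/2}+3)\leq4L^{2N/3}.
\]
This is false for $N\geq18$.

Suppose $\operatorname{tr}\phi_*=-2$. We have $\omega(K)=\delta m$ with $\delta$ prime to $\Delta$. If $m$ is odd and $N$ is even, the character $\chi=(-1)^\omega$ is nontrivial on $K$. Then $H_1(Y;\C_\chi)=H_1(M;\C_\chi)\neq0$. By Lemma~\ref{seif} all three $\chi(c_i)$ equal $-1$, which contradicts $c_1c_2c_3=1$.

In the remaining cases let $\zeta=-e^{2\pi i/N}$ if $m$ is even, and $\zeta=-e^{\pi i/N}$ if $N$ is odd. This is an $N$-th root of unity of order at least $N/2$, so $\chi=\zeta^\omega$ is nontrivial on $f$ by Lemma~\ref{fiber}. The gluing formula and Lemma~\ref{seif}(b) give
\[
\frac14\sin\frac{\pi}{N}\leq|\tau(Y,\chi)|=\frac{|p_M(\zeta)|}{|\zeta-1|\,|\zeta^{\delta m}-1|}
=\Bigl|\frac{\zeta+1}{\zeta-1}\Bigr|^2\,\frac{|\zeta^m-1|}{|\zeta^{\delta m}-1|}.
\]
If $m$ is even then $N\geq24$ and $\zeta^m=e^{2\pi i/\Delta}$, so the right side is at most $\tan^2(\pi/N)$. If $N$ is odd it is at most $\tan^2(\pi/2N)/\sin(\pi/\Delta)$, where $\sin(\pi/\Delta)\geq 2/\Delta\geq6/N$. In both cases the right side is less than $1/(2N)$, while the left side exceeds $1/(2N)$.
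\end{proof}

From now on $j\in\{3,4,6\}$ denotes the order of $\phi_*$.

\section{Edge size and genus two splittings}\label{edge}

Let $G$ be the quotient of $\pi_1(M)$ by the normal closure of $\Lambda$. This section is devoted to the proof of the following.

\begin{prop}\label{cyclic}
If $\Delta=6$ then $G$ is cyclic.
\end{prop}

We assume throughout the section that $\Delta=6$ and that $G$ is not cyclic.

\subsection{Parallel edges}

Let $S\subset M$ be an orientable surface, transverse to $F$, whose boundary slope is not $\beta$ and whose boundary meets $\partial F$ minimally. The arcs of $S\cap F$ are called \emph{edges}. A \emph{family} is a maximal set of edges that are mutually parallel in $S$. A \emph{loop} is an edge with both ends on one component of $\partial F$.

The components of $\partial F$ are coherently oriented. So by the parity rule \cite{cgls}, every edge joins two oppositely oriented components of $\partial S$. The reduced graph on $S$ is therefore bipartite. If $S$ is connected of genus $g$ with $s$ boundary components, Euler's formula shows that
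\begin{equation}\label{count}
\text{there are at most }\max\{1,\,2s+4g-4\}\text{ families}.
\end{equation}

The proof of the next lemma follows \cite[\S\S3.2--3.3]{valdez}.

\begin{lem}\label{size}
A family containing an edge which is essential in $F$ has at most $m$ edges. If it has exactly $m$ edges, then they are not loops.
\end{lem}

\begin{proof}
The consecutive edges of the family are isotopic in $F$ to the arcs $e_i=\phi^i(e_0)$ for $i=0,1,\dots$. Since $\phi$ is pseudo-Anosov, no two of the arcs $e_i$, $i\in\Z$, are isotopic. Regard the components of $\partial F$ as vertices $v_i=\phi^i(v_0)$ in $\widehat F$, with $e_i$ running from $v_i$ to $v_{i+p}$. Let $n=\gcd(p,m)$, and let $z_i=\phi^i(z_0)$ be the cycle with edges $e_i,e_{i+n},\dots,e_{i+m-n}$.

Assume the family has at least $m$ edges. Then $z_0,\dots,z_{n-1}$ are disjoint embedded cycles which contain all the vertices. If one of them is trivial in $\widehat F$, an innermost one bounds a disk with no vertices inside. Then $z_0$ and $z_n$ bound such disks, on the same side. As they differ only in the edges $e_0$ and $e_m$, these edges are isotopic, a contradiction. So all the $z_i$ are nontrivial.

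If the edges are loops, then $e_0$ and $e_m$ are nontrivial loops at $v_0$ in an annulus of $\widehat F-(z_1\cup\dots\cup z_{m-1})$ that contains no other vertex. Again they would be isotopic.

Now assume the family has at least $m+1$ edges. If both ends of $e_m$ lie on the same side of $z_0$, then either $e_m$ is parallel to $e_0$ or $z_n$ is trivial. So they lie on opposite sides. Then $n=1$, and $e_0,\dots,e_m$ cut $F$ into a disk. Every path in $M$ with ends on $\partial M$ is properly homotopic into $F$, so these edges generate $G=\pi_1(M/\partial M)$. They all represent the same element, so $G$ is cyclic, contrary to our assumption.
\end{proof}

If $R$ is a union of components of $F$ cut along $S$, the arcs of $\partial F$ in $\partial R$ are its \emph{corners}. If there are $n$ corners, the \emph{area} of $R$ is $a(R)=n/2-\chi(R)$. The total area of $F$ is $m$. The only components of negative area are disks with no corner or with one corner.

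\subsection{Thin position}

Let $V_1,V_2\subset Y$ be fibered neighborhoods of two singular fibers. Join them by a vertical annulus, and attach to them a 1-handle along a spanning arc of this annulus. The result is one side $H_1$ of a genus two Heegaard splitting $Y=H_1\cup_\Sigma H_2$. The cocore of the 1-handle is a meridian disk $D_1$ of $H_1$, and the rest of the annulus is a meridian disk $D_2$ of $H_2$. A regular fiber on $\partial V_1$ gives a curve $f_1\subset\Sigma$ disjoint from $D_1\cup D_2$.

Put $K$ in thin position with respect to $\Sigma$. By Gabai's argument (\cite[\S4]{gabai}; see \cite{rieck} for Heegaard surfaces), one of the following holds:
\begin{itemize}
\item $K$ is isotopic into $\Sigma$;
\item among the level surfaces that meet $K$ the largest number $s\geq2$ of times there is one, again denoted $\Sigma$, such that all edges of $S=\Sigma\cap M$ are essential in $F$.
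\end{itemize}
We exclude these possibilities in the next three lemmas.

\begin{lem}\label{s4}
The cases $s\geq4$ do not occur.
\end{lem}

\begin{proof}
There are $3ms$ edges, so $3s\leq 2s+4$ by \eqref{count} and Lemma~\ref{size}. Hence $s=4$, there are twelve families, each has $m$ edges, and all faces of the reduced graph are quadrilaterals. After removing trivial circles, $S$ meets $M$ cut along $F$, which is $F\times I$, in bigons and quadrilaterals. Isotope these disks so that their only tangencies with the fibers are saddles, at distinct levels \cite{thurston}. Each quadrilateral then has one saddle, and the bigons have none.

Each family contains the top side of one quadrilateral and the bottom side of one quadrilateral. Replace $F$ by a fiber just above the lowest saddle, and let $Q$ be the quadrilateral containing this saddle. A family containing a top side of $Q$ now has $m+1$ edges, unless it also contains a bottom side of $Q$. So the four sides of $Q$ are joined in pairs by two families. Since $S$ is connected there are no other families, a contradiction.
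\end{proof}

\begin{lem}\label{s2}
The case $s=2$ does not occur.
\end{lem}

\begin{proof}
Here $K$ meets each $H_i$ in one trivial arc, and there are $6m$ edges. Remove the circles of $S\cap F$ that are trivial in $S$. No remaining circle is trivial in $F$. Otherwise we could compress $S$ to a surface of genus at most $1$ with the same edges, and these would lie in at most four families. So all components of $F$ cut along $S$ have nonnegative area.

Choose $i$ so that $R=F\cap H_i$ has $a(R)\leq m/2$. The manifold $X=H_i\cap M$ is a genus three handlebody, $R$ is incompressible in $X$, and the $6m$ corners of $R$ span the annulus $A=X\cap\partial M$. A component of $R$ with $n$ corners has area at least $n/6$ unless it is a bigon. Hence $R$ contains at least $3m/2$ bigons.

\smallskip\noindent\emph{Step 1: there are two bigons whose four edges lie in distinct families.}
Number the corners consecutively along $A$ by $\Z/6m$. An edge joins a corner $x$ on the first component of $\partial S$ to a corner $x+\delta$ on the second. The number $\delta$ is constant on each family, and the edge is a loop exactly when $m$ divides $\delta$. The two edges of a bigon have opposite values of $\delta$. They lie in distinct families, because they are isotopic in $F$.

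Suppose every two bigons share a family. No family meets all the bigons, by Lemma~\ref{size}. So the bigons use exactly three families, each pair of which is joined by a bigon, and each of these families has $m$ edges. On these families $\delta=-\delta$, so they consist of loops. This contradicts Lemma~\ref{size}.

\smallskip\noindent\emph{Step 2: cutting along these bigons.}
Let $V$ be $X$ cut along the two bigons, and call their four copies in $\partial V$ \emph{scars}. The annulus $A$ is cut into four rectangles. Since $F$ crosses the core of $A$ coherently, each rectangle runs from the positive side of a bigon to the negative side of a bigon. So the rectangles and scars form either one annulus $Z_1$ with four scars, or two annuli $Z_1,Z_2$, each with one scar from each bigon. The direction of the core of $A$ is reversed at each scar as we travel along the core $z_l$ of $Z_l$.

If there are two annuli, then both are essential in $\partial V$, since no two of the four edges are parallel. As $\chi(V)=0$, in either case $V$ is a union of solid tori.

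There is a disk in $X$ that meets $A$ in one spanning arc and misses the two bigons. To see this, take a bridge disk that meets them minimally. No arc of intersection cuts off a disk without corners from a bigon, for surgery on an outermost such arc would reduce the intersection. If any arc remains, take an outermost subdisk of the bridge disk away from $A$. Together with half of a bigon it gives, after a push-off, the required disk.

So we may assume that $z_1$ is a longitude of its solid torus $U_1$. If $z_2$ exists, it misses the disk, and so it lies on a second solid torus $U_2$.

\smallskip\noindent\emph{Step 3: simplifying $R$.}
A boundary compression of $R$ along an arc in $S$ is realized by an isotopy of $F$ that fixes $\partial F$. It lowers $a(R)$ by $1$ and attaches a band to the part of $F$ on the other side of $S$. So all edges remain essential in $F$ as long as no component of $R$ has negative area.

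The components of $R$ in $V$ are meridian disks, boundary parallel disks and boundary parallel annuli. Consider an outermost boundary parallel component, and the region of $\partial V$ to which it is parallel.
\begin{itemize}
\item If it has no corners, it is an annulus. Either the region lies in $S$, and we remove the annulus by an isotopy, or the region contains $Z_l$, and then $Z_l$ has no corners at all.
\item If it has corners and is not a bigon, we boundary compress it into bigons, along arcs of the region that miss $Z_l$.
\item If it is a bigon, we cut it off from $V$ and regard it as a new scar. The region contains an odd number of scars. If there is one, the bigon is parallel to that scar. If there are three, we have a third parallelism class of bigons, and $Z_1$ is left with two scars.
\end{itemize}
At the end we have two or three \emph{stacks} of parallel bigons, and every other component of $R$ with corners is a meridian disk of $V$. No component has negative area. If $z_l$ is a longitude, each meridian disk in $U_l$ has at least three corners. Since $a(R)\leq m/2$, there are at most $m$ such disks in all.

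Call a subarc of $z_l$ between consecutive corners a \emph{return arc} if it leaves and reaches the same side of the same meridian disk. It contains an odd number of scars. If return arcs exist, there is an innermost one facing each of the two directions along $U_l$, and at least one of these contains a single scar. A boundary compression along it removes two corners from the meridian disk and adds a bigon to the stack of that scar. We call this a \emph{reduction}. By Lemma~\ref{size}, a stack never has more than $m$ bigons.

\smallskip\noindent\emph{Step 4: counting corners.}
Suppose there are two stacks and every $z_l$ is a longitude. After all possible reductions each meridian disk has one corner. So $6m\leq 2m+2m+m$, which is false.

Thus either there are three stacks, or $z_2$ exists and winds $p\neq1$ times around $U_2$. In the latter case perform all possible reductions in $U_2$. If $p=0$ then no corners remain on $Z_2$. If $p\geq2$ then no component of negative area appears. The meridian disks of $U_2$ are then coherently cooriented, since otherwise at least $2p$ subarcs of $z_2$ would each contain a scar. So all corners on $Z_2$ lie in one of its two rectangles. The edges of these disks span the annulus $\partial U_2-Z_2$, from one side of this rectangle to the other, and so they lie in at most two families. Hence $Z_2$ carries at most $2m$ corners.

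In both cases $Z_1$ has two scars, from distinct stacks of sizes $b$ and $b'$. At most $2m$ corners lie outside $Z_1$ and these two stacks. Let $n$ be the number of meridian disks in $U_1$. If $n>0$ then $z_1$ has exactly two return arcs, and the two rectangles of $Z_1$ carry $l$ and $l+n$ corners, with $l\geq n$. We can perform $l$ reductions at either scar. So $b+l\leq m$ and $b'+l\leq m$, and
\[
6m\leq2b+2b'+(2l+n)+2m\leq 6m-2l+n<6m.
\]
Therefore $n=0$ and $b=b'=m$, and the remaining $2m$ corners either lie in one rectangle of $Z_2$ or belong to a third stack of $m$ bigons. The numbers of the two corners of a bigon in the first stack then differ by a multiple of $m$. This gives a family of $m$ loops, contradicting Lemma~\ref{size}.
\end{proof}

\subsection{Knots on the Heegaard surface}

\begin{lem}\label{s0}
$K$ is not isotopic into $\Sigma$.
\end{lem}

\begin{proof}
Suppose $K\subset\Sigma$. It is nonseparating, since $\omega(K)\neq0$ in $\Z/N$. If $K$ misses a meridian disk of some $H_i$, then it is trivial, a cable of a core of $H_i$, or a core of $H_i$. The first two are impossible because $M$ is hyperbolic, and the third makes $G$ cyclic. So $K$ meets every meridian disk of $H_1$ and $H_2$, and hence meets each of them at least twice.

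The curve $K$ cannot be isotoped off $f_1$ either. Otherwise it would miss the preimage in $Y$ of an arc in $B$ joining the first and third cone points. Then $K$ would lie in a solid torus whose complement is Seifert fibered with incompressible boundary, and $M$ would not be hyperbolic.

The twice punctured torus $S=\Sigma\cap M$ is essential in $M$, so we may assume that all components of $S\cap F$ are essential in both surfaces. The slope of $S$ is at distance $1$ from $\alpha$, so its distance $\delta$ from $\beta$ is prime to $6$. There are $\delta m$ edges in at most four families. Hence $\delta=1$.

Identify $H_i\cap M$ with $H_i$ by pushing $H_i\cap\partial M$ onto an annular neighborhood $A$ of $K$ in $\Sigma$. The surfaces $R_i=F\cap H_i$ are then properly embedded and incompressible in $H_i$, and $a(R_1)+a(R_2)=m$. Each $\partial R_i$ crosses $A$ coherently $m$ times. The multicurves $\partial R_1$ and $\partial R_2$ agree outside $A$. Inside $A$ they differ by a shift of $6m$ places along one boundary circle, because $\alpha$ meets $\partial F$ in $6m$ points.

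Fix a lift $\widetilde K$ of $K$ to the universal cover $\mathbb H^2$ of $\Sigma$, and order the two arcs at infinity on its two sides in the direction of $\widetilde K$. A line $x$ crossing $\widetilde K$ has an endpoint $x^\pm$ in each arc. Let $C$ be a multicurve crossing $K$ coherently $m$ times, and let $y_l$, $l\in\Z$, be its lifts that cross $\widetilde K$, in order. Define
\[
t(x,C)=\tfrac12\sum_l\bigl(\sgn(x^+-y_l^+)-\sgn(x^--y_l^-)\bigr).
\]
This is the position of $x^+$ in the sequence $(y_l^+)$ minus the position of $x^-$ in the sequence $(y_l^-)$. It has the following properties.

\begin{enumerate}
\item[(i)] If $x,x'$ are lifts of disjoint curves, then $|t(x,C)-t(x',C)|\leq m$. Indeed, a translate of $x'$ along $\widetilde K$ lies between $x$ and the next translate of $x$, so both positions increase by amounts in $[0,m]$.
\item[(ii)] If $R'$ is obtained from $R$ by a boundary compression along an arc that misses $K$, then $|t(x,\partial R)-t(x,\partial R')|\leq1$. Indeed, $R'$ can be pushed off $R$ to one side, so the two sequences of lifts interleave. Both positions then move by at most $1$, in the same direction.
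\item[(iii)] $|t(x,\partial R_1)-t(x,\partial R_2)|\geq4m$. Indeed, the shift inside $A$ contributes $6m$. On each side of $\widetilde K$ the lifts of $\partial R_1$ and $\partial R_2$ agree until they reach another lift of $A$, and at most $m$ of them reach the same one. So each side changes the count by at most $m$.
\end{enumerate}

We claim that $\partial D_i$ has a lift $x_i$ crossing $\widetilde K$ with $|t(x_i,\partial R_i)|\leq a(R_i)$. Starting from $R_i$, repeatedly discard components without corners, and boundary compress along arcs that miss $K$ whenever this does not split off a disk without corners. No disk with one corner can appear. So the process stops, after at most $a(R_i)$ compressions, at an incompressible surface $R'$. By (ii) it is enough to find $x_i$ with $t(x_i,\partial R')=0$.

Put $\partial D_i$, $\partial R'$ and $K$ in pairwise minimal position, and remove the circles of $D_i\cap R'$. If $D_i$ misses $R'$, any lift of $\partial D_i$ crossing $\widetilde K$ will do. Otherwise an outermost subdisk of $D_i$ is a boundary compressing disk for $R'$, along an arc $w\subset\partial D_i$.

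Suppose $w$ can be isotoped off $K$ in $\Sigma$ cut along $\partial R'$. Then the compression must split off a disk without corners. Its boundary misses $K$ and so is trivial in $\Sigma$, which contradicts minimal position. Hence $w$ has a lift which crosses $\widetilde K$ and whose ends lie on lifts of $\partial R'$ disjoint from $\widetilde K$. The lift $x_i$ of $\partial D_i$ that contains it meets none of the lifts of $\partial R'$ that cross $\widetilde K$. This proves the claim.

Now let $x$ be a lift of $f_1$ that crosses $\widetilde K$. By (i) and the claim, $|t(x,\partial R_i)|\leq m+a(R_i)$ for $i=1,2$. These two bounds add up to $3m$, contradicting (iii).
\end{proof}

Lemmas~\ref{s4}, \ref{s2} and \ref{s0} prove Proposition~\ref{cyclic}.

\section{The case $\Delta=6$}\label{six}

In this section $\Delta=6$, so $G$ is cyclic. Choose a basis $\beta,\kappa$ of $\Lambda$ with $\omega(\kappa)=m$ and $\alpha=\beta+6\kappa$. Let $\zeta=e^{2\pi i/j}$ and $\OO=\Z[\zeta]$. Then $\pi_1(M(\beta))=\OO\rtimes\Z$ maps onto the group $\Gamma=\OO\rtimes\Z/j$ of isometries $z\mapsto\zeta^lz+v$ of $\C$. The linear part of $\kappa$ is $\zeta^m$, and we divide the argument according to its order $r$.

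Let $\pp=(\sqrt{-3})$ if $j=3,6$, and $\pp=(1+i)$ if $j=4$. In each case the quotient $\Gamma_\pp=(\OO/\pp)\rtimes\Z/j$ of $\Gamma$ is not cyclic.

\begin{lem}\label{r3}
The cases $r\geq3$ do not occur.
\end{lem}

\begin{proof}
Let $q=3$ if $j=3,6$, and $q=2$ if $j=4$. Then $q$ is prime to $m$, so the $q$-fold cyclic cover $M'$ of $M$ is a hyperbolic knot manifold. The slopes $\alpha,\beta$ lift to slopes at distance $6/q\geq2$, and $M'(\alpha)$ covers $Y$.

The group of $Z=M'(\beta)$ acts on $\C$ by translations and possibly half-turns. The core $K'$ of this filling represents $\kappa^q$, which acts trivially or as a half-turn. Project $\C$ linearly to $\R$, taking $\OO$ onto $\Z$. We obtain an action of $\pi_1(Z)$ on the line with vertex set $\frac12\Z$. It has no global fixed point, it preserves the alternating two-coloring of the vertices, and $K'$ fixes a vertex. So there is a nonempty closed surface $S\subset Z$ dual to this action and disjoint from $K'$.

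Over all such $S$ and all isotopies of $K'$, minimize the sum of the squares of the genera of the components of $S$, and then their number. Then $S$ is incompressible in $M'$. No component is a sphere or a boundary parallel torus, since these can be discarded. So all components have genus at least $2$, and they compress in both $Z$ and $M'(\alpha)$.

Let $X$ be the piece of $Z$ cut along $S$ that contains $K'$. Then $X$ contains a compressing disk for $S$. By Lemma~\ref{known}(c), $K'$ is isotopic in $X$ to a curve on $S$. Push it across $S$ into the adjacent piece, which has the other color and so is not $X$. Now $S$ compresses in the complement of $K'$, contradicting minimality.
\end{proof}

\begin{lem}\label{r2}
The case $r=2$ does not occur.
\end{lem}

\begin{proof}
Here $j=4$ or $6$, and $\kappa$ acts as a half-turn. So $\pi_1(Y)$ maps onto $\Gamma$, and $f$ maps to $1$. Each $c_i$ has finite order in $\Gamma$, and is nontrivial there because $\Gamma$ is not cyclic. So each $c_i$ acts as a rotation. We first show that all $a_i\geq3$.

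Let $\ve=\zeta^2$, and let $R$ be the principal ideal domain $\Z[\ve]$. We use homology with coefficients in $R$, twisted by the character $\ve^\omega$. This character is trivial on $\Lambda$. The Wang sequence gives
\[
H_1(M(\beta);R)=R^2/(\ve\phi_*-1)R^2\cong R/2,
\]
which is a field. The quotient of this group by the class of $\kappa$ is $H_1(G;R)$, which vanishes because $G$ is cyclic. Hence $H_1(\partial M;R)=R\beta\oplus R\kappa$ maps onto $H_1(M;R)$.

It follows that $H_1(M,\partial M;R)$ embeds in $H_0(\partial M;R)=R$. By duality, $H_1(M;R)$ is torsion free and of rank one. Identify it with $R$ so that $\beta=2$ and $\kappa=u$, where $u\notin2R$. The class $u\beta-2\kappa$ is null-homologous in $M$, so it is isotropic for the sesquilinear intersection form on $H_1(\partial M;R)$. Thus $u=\bar u$ is an odd integer, and $\alpha=2+6u$ is divisible by $4$.

Consequently there is a homomorphism $\rho:\pi_1(Y)\to(R/4)\rtimes\langle\ve\rangle$, with linear part $\ve^\omega$, which sends $\kappa$ to a translation by a unit. It is onto. If $j=6$ the target has trivial center, so $\rho(f)=1$. If $j=4$, we may assume that $c_2$ acts in $\Gamma$ as a rotation of order $4$. Then $\rho(c_2)^2=\rho(f)^2=1$, while $a_2$ is even and $b_2$ is odd, so again $\rho(f)=1$.

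Suppose some $a_i=2$. Then $c_i$ acts in $\Gamma$ as a half-turn, so $\rho(c_i)$ is a translation of order at most $2$. It is therefore trivial in the quotient $(R/2)\rtimes\langle\ve\rangle$, and this quotient is generated by one other $c_l$. But the quotient is $(\Z/2)^2$ or $A_4$. So all $a_i\geq3$.

There is a homomorphism $\Gamma\to\Z/2$ which is nontrivial on $\kappa$. For $j=6$ take $\omega$ modulo $2$. For $j=4$ take the first factor of $\Gamma_\pp=\Z/2\times\Z/4$; it is nontrivial on $\kappa$ because $G$ is cyclic. The corresponding double cover $M'$ is a hyperbolic knot manifold, and $\alpha,\beta$ lift to slopes at distance $3$. After reordering the $a_i$, the base of $M'(\alpha)$ is $S^2(a_1/2,a_2/2,a_3,a_3)$, which is hyperbolic with four cone points. By Lemma~\ref{known}(d), $M'(\beta)$ contains an incompressible surface of genus at least $2$. This is impossible, since $M'(\beta)$ is flat.
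\end{proof}

\begin{lem}\label{r1}
The case $r=1$ does not occur.
\end{lem}

\begin{proof}
Here $\kappa$ acts as a translation by some $v\in\OO$, and $v\notin\pp$ because $G$ is cyclic. The character $\psi=\zeta^\omega$ is trivial on $\Lambda$. The space $H_1(M(\beta);\C_\psi)$ has dimension one, and it is spanned by $\kappa$ since $v\neq0$. So $H_1(M;\C_\psi)$ is spanned by $\beta$ and $\kappa$, and by duality it has dimension one. Hence $\beta=0$ and $\alpha\neq0$ in this space, which gives $H_1(Y;\C_\psi)=0$.

The group $\pi_1(Y)$ maps onto $(\OO/6)\rtimes\Z/j$. The center of this group consists of the translations $x$ with $(\zeta-1)x=0$, and these lie in $\pp$. So $\pi_1(B)$ maps onto $\Gamma_\pp$. By Lemma~\ref{seif}(a) we may assume $\psi(c_1)=1$. Then $c_1$ is a nonzero translation in $\Gamma_\pp$, since $\Gamma_\pp$ is not cyclic.

Let $M'$ and $Y'$ be the $j$-fold cyclic covers of $M$ and $Y$. A faithful character of $\OO/\pp$ gives a character $\chi$ of their groups. The base of $Y'$ is a sphere, and $\chi$ is nontrivial at its $j\geq3$ cone points above the first cone point of $B$. So $H_1(Y';\C_\chi)\neq0$ by Lemma~\ref{seif}(a). On the other hand, $\chi$ is nontrivial on every boundary torus of $M'$, because $\zeta^lv\notin\pp$ for all $l$. Filling $M'$ along the lifts of $\beta$ gives the 3-torus, and therefore
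\[
H_1(Y';\C_\chi)\cong H_1(M';\C_\chi)\cong H_1(T^3;\C_\chi)=0.\qedhere
\]
\end{proof}

\section{The cases $\Delta\geq7$}\label{seven}

Place the maximal cusp of $M$ at $\infty$ in the upper half-space, with its boundary at height $1$. Then $\Lambda$ is a lattice in $\C$, whose area we denote by $\area$. By the 6-theorem \cite{agol1,lackenby} and geometrization, $|\alpha|,|\beta|\leq6$. Also $\area\geq2\sqrt3$ by \cite{ghmty}. As $\Delta\cdot\area\leq|\alpha|\,|\beta|$, the assumption $\Delta\geq7$ gives
\begin{equation}\label{cusp}
\area\leq\tfrac67|\beta|\leq\tfrac{36}{7}<5.24\qquad\text{and}\qquad|\beta|>4.
\end{equation}

\subsection{Necklaces}

We use the following consequence of the bound $\area\leq5.24$, proved in \cite[\S1]{ghmty}. There is an element $g\in\pi_1(M)$, taking the horoball at $\infty$ to a tangent horoball, such that $\Lambda*\langle g\rangle\to\pi_1(M)$ is onto and not injective. Define the \emph{length} of a word to be its number of letters $g^{\pm1}$, and let $k$ be the least length of a nontrivial element of the kernel. Then $k\leq7$. Moreover, $M$ is a Dehn filling of a full necklace manifold, whose 1-handle represents $g$ and whose 2-handle runs at most $k$ times over the 1-handle.

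In other words, $M=C\cup_\Sigma H$, where $C$ is $\partial M\times I$ with a 1-handle attached and $H$ is a genus two handlebody. Here $\pi_1(C)=\Lambda*\langle g\rangle$. A meridian $w$ of $H$ meets the belt circle $d$ of the 1-handle at most $k$ times, and $w\cup d$ cuts $\Sigma$ into disks. Since $M$ is hyperbolic, the splitting is irreducible and no meridian of $H$ is trivial in $\pi_1(C)$. So every meridian of $H$ meets $d$ at least $k$ times, and $w$ meets it exactly $k$ times.

Compressing $\Sigma$ along $d$ gives a copy of $\partial M$ with two vertices. On it the arcs of $w$ form a graph whose faces are disks. We call an arc a \emph{link} if it joins the two vertices and a \emph{loop} otherwise. Loops occur where consecutive points of $w\cap d$ have opposite signs.

Choose coordinates in which $g(z)=u-1/z$. The word of $w$ is then a cyclic product of maps $z\mapsto x_i-1/z$, one for each arc. We call $x_i$ the \emph{vector} of the arc. It lies in $\Lambda$ for a loop, and in $\pm(u+\Lambda)$ for a link, according to the direction in which the link is traversed. A parallelism class of links has a well defined vector in $u+\Lambda$. We need the following elementary facts.

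\begin{enumerate}
\item[(N1)] We may take $w$ and $d$ invariant under the hyperelliptic involution $\iota$. It reflects each nonseparating curve, with two fixed points, and it acts on the torus as $-1$, exchanging the vertices. So the cyclic sequence of vectors of a nonseparating curve is a palindrome, and the reflection preserves the signs of its crossings with $d$.
\item[(N2)] The vectors of two classes of links differ by a primitive element of $\Lambda$. If there are no loops, there are either three classes, whose differences generate $\Lambda$, or four classes, which form a parallelogram in their cyclic order at a vertex. If there are loops, they all have vector $\pm\ell$ for one primitive $\ell$. (A loop around the other vertex would cross its image under $\iota$.) The classes of links then lie on two adjacent lines of $u+\Lambda$ parallel to $\ell$, and both lines are used.
\item[(N3)] Label the ends at one vertex cyclically by $\Z/k$, and transfer the labels to the other vertex by $\iota$. The arcs pair the labels by an involution $\mu$, which reverses the block of labels of each class of links. The 1-handle pairs them by a reflection $h$ of $\Z/k$. Since $w$ is connected, $\mu$ and $h$ together act transitively. If there are no loops, $h\mu$ is a $k$-cycle.
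\end{enumerate}

Define the continuants by $E(\,)=1$, $E(x_1)=x_1$ and
\[
E(x_1,\dots,x_i)=x_iE(x_1,\dots,x_{i-1})-E(x_1,\dots,x_{i-2}).
\]
The continuant of a string of consecutive vectors is, up to sign, the lower left entry of an element of $\pi_1(M)\subset PSL_2(\C)$. So it is zero or has modulus at least $1$. In particular $|x_i|\geq1$, since $x_i=0$ would give an element of order $2$. Since $w=1$ in $\pi_1(M)$, there is a sign $\ve$, independent of the starting point, with
\begin{equation}\label{frieze}
E(x_1,\dots,x_i)=\ve\,E(x_{i+2},\dots,x_{k-1})\qquad(0\leq i\leq k-2).
\end{equation}

\begin{lem}\label{magic}
No separating meridian of $H$ represents $[g',\lambda g'\lambda'g'\lambda]$, where $\pi_1(C)=\Lambda*\langle g'\rangle$ and $\lambda,\lambda'$ is a basis of $\Lambda$. Moreover, $w$ is nonseparating.
\end{lem}

\begin{proof}
The standard diagram of the $(2,2,2)$ pretzel link gives the presentation
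\[
\langle x,y,z\mid[y,x^{-1}yz^{-1}],\ [z,y^{-1}zx^{-1}]\rangle.
\]
With $\lambda=y^{-1}$, $\lambda'=x^{-1}yz^{-1}$ and $g'=z$, this becomes $\Lambda*\langle g'\rangle$ modulo the word in the statement. So $C$ with a 2-handle attached along such a meridian has the group of the magic manifold. It is the magic manifold, by geometrization and rigidity, and its complement in $M$ is two solid tori. By Lemma~\ref{known}(b), $M$ is one of Gordon's manifolds. These have a null-homologous slope, which contradicts $m\geq3$.

Suppose $w$ separates. Each side is a once punctured torus containing $k/2$ arcs of $d$, in at least two parallelism classes. A class of odd size contains a fixed point of $\iota$, and $d$ has only two of these. So $k=6$, and on each side the classes have sizes $1$ and $2$. The two parallel arcs are exchanged by $\iota$, so they are coherently oriented.

Thus one side has a basis of the form $g'$ and $V=\lambda g'\lambda'g'\lambda''$, with $w=[g',V]$. Here $\lambda,\lambda''\neq1$ because $w$ has length $6$. The words $(g')^nV$ represent nonseparating simple curves, and (N1) for large $n$ gives $\lambda''=\lambda$. Since the faces of the graph are disks, $\lambda$ and $\lambda'$ generate $\Lambda$. This contradicts the first statement.
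\end{proof}

\subsection{Levels}

Lift $w$ to the infinite cyclic cover defined by $\omega$, and number the lifts of $d$ by $\Z$. Each point of $w\cap d$ then has a \emph{level}. The \emph{height} of an arc of $w$ is the change of level along it. A loop with vector $\ell$ has height $\omega(\ell)\in m\Z$. A link with vector $u+\lambda$ has height $\omega(g)+\omega(\lambda)$, and $\omega(g)$ is prime to $m$. By (N2), two classes of links of equal height differ by $\pm\beta$.

Let $x,y$ be a basis of $\pi_1(H)$, with $x$ dual to the disk bounded by $w$ and $y$ disjoint from that disk. Put $n=|\omega(y)|$. Then $\pi_1(M)=\langle x,y\mid d\rangle$, and the Fox derivative $\partial d/\partial x$ counts the points of $w\cap d$ with their signs and levels. So, up to a factor $\pm t^i$,
\begin{equation}\label{fox}
\sum_{w\cap d}\pm\,t^{\text{level}}=\frac{t^n-1}{t-1}\,p_M(t).
\end{equation}

\begin{lem}\label{poly}
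We have $n>0$, and the polynomial \eqref{fox} is one of the following:
\begin{enumerate}
\item[(a)] $1+t^2+t^3+\dots+t^{m-1}+t^{m+1}$, with $j=6$, $n=1$ and $3\leq m\leq7$;
\item[(b)] $1+t+\dots+t^5$, with $j=6$, $n=2$ and $m=3$;
\item[(c)] $1+t+2t^2+t^3+t^4$, with $j=4$, $n=1$ and $m=3$.
\end{enumerate}
\end{lem}

\begin{proof}
If $n=0$ then the signs add up to zero. By (N1) and (N2), the sequence of vectors is $(a,\ell,-b,\ell)$ or $(a,a,\ell,-b,-b,\ell)$, with $a$ and $b$ on adjacent lines parallel to $\ell$. The class of $w$ in $H_1(C)$ is the sum of its vectors. This is a primitive element of $\Lambda$ or twice one. But it vanishes in $H_1(M)$, so it is a multiple of $m\beta$, a contradiction.

So $n>0$. The value of \eqref{fox} at $t=1$ is $mn$, $2mn$ or $3mn$ for $j=6,4,3$ respectively. It is at most $k\leq 7$, which gives the list.
\end{proof}

We normalize the signs and levels so that \eqref{fox} is exactly the polynomial listed. The involution $\iota$ reflects the levels about the middle degree of this polynomial.

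\begin{lem}\label{loops}
There are no loops.
\end{lem}

\begin{proof}
If there are loops, there is a negative crossing. So we are in case (a) with $m\leq5$. There is one negative crossing, or else $m=3$ and there are two.

We may choose $x$ with $\omega(x)=0$. No letters $x^{\pm1}$ cancel in the word of $d$. Indeed, a cancelling subarc of $d$, closed up along $w$, would be a meridian of $H$ that meets $d$ fewer than $k$ times. As $\ker\omega$ is finitely generated, Brown's criterion \cite{brown} says that the highest and the lowest level each occur once. So all levels lie in $[0,m+1]$, and the levels $0$ and $m+1$ each occur once.

We note two consequences. First, if the loops have height $0$ then $\ell=\pm\beta$, and by (N2) the classes of links have just two heights, which differ by $m$. Second, suppose a negative crossing has two positive neighbors along $w$. Then the loops have height $0$, since otherwise both neighbors would be at level $0$, or both at level $m+1$.

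We also need an estimate. Suppose $k=7$ and the vectors are $(a,a,c,b,z,b,c)$. By \eqref{frieze}, $z=\pm((ca-1)^2-c^2)$ and $b(bz-2)=\pm(a^2-1)$. Put $\sigma=|a-1|+|a+1|\geq2|a|$. For $|a|\geq2$ we get
\begin{equation}\label{est}
|z|\geq(|a-1|-1)(|a+1|-1)=\tfrac12\sigma^2-\sigma-|a|^2\geq|a|^2-2|a|.
\end{equation}

Along a run of positive crossings the levels form an arithmetic progression modulo $m$, with difference prime to $m$. We list the possible runs up to reversal.

\setcounter{case}{0}
\begin{case}
One negative crossing.
\end{case}
It is fixed by $\iota$, so its level is $(m+1)/2$, and $m$ is $3$ or $5$. The positive run starts and ends at this level. It is $2,0,4,2$ for $m=3$, and $3,4,0,6,2,3$ or $3,0,2,4,6,3$ for $m=5$. The first two have links whose heights differ by $2m$, which is impossible. In the third, the vectors have the form above with $a=\pm\beta$ and $z-b\in\{0,\pm\beta\}$. By \eqref{cusp} and \eqref{est}, $|z|\geq2|\beta|$, so $|b|\geq|\beta|$. Then $|b(bz-2)|>|\beta|^2+1\geq|a^2-1|$, a contradiction.

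\begin{case}
Two negative crossings which are not consecutive.
\end{case}
Their levels are $1,3$ or $2,2$, and each has two positive neighbors at its own level. So the levels are $2,2$, and the positive levels are $0,2,2,2,4$. One positive run is then $2,0,4,2$, which is impossible as before.

\begin{case}
Two consecutive negative crossings.
\end{case}
Their levels are $1$ and $3$, and the positive run is $3,4,2,0,1$ or $0,1,2,3,4$. The vectors have the form above, where $c,a,a,c$ are the links of the positive run and $b$ is the vector of the loops.

For the first run the loops have height $0$, so $b=\pm\beta$. Then $|a|^2+1\geq16|z|-8$, and in particular $|a|\geq\sqrt7$. With \eqref{est} this gives $15|a|^2-32|a|-9\leq0$, which is false for $|a|\geq\sqrt7$.

For the second run the loops have height $\pm3$. The classes $a,c$ have height $1$, and the remaining link is alone in its class. If $a=c$ then $w=U^5V$, with $U$ and $V$ of lengths $1$ and $2$. Then $[U,V]$ is a nontrivial relation of length at most $6$, contradicting $k=7$. If $a\neq c$, these classes lie on different lines. Up to symmetry, the labels in (N3) then give $\mu=(0\,3)(1\,2)(4\,5)(6)$. The link labelled $6$ is adjacent along $w$ to a loop, so $h(6)=0$ or $3$. Accordingly $\{6,0,3\}$ or $\{4,5\}$ is invariant under both $\mu$ and $h$, contradicting (N3).
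\end{proof}

\subsection{Necklaces without loops}

\begin{lem}\label{noloops}
The cases $\Delta\geq7$ do not occur.
\end{lem}

\begin{proof}
By Lemma~\ref{loops} all arcs are links. They form three or four blocks, at most two of which have odd size. If $h(i)=\rho-i$, then $h\mu$ translates the block $[i_1,i_2]$ by $\rho-i_1-i_2$. Trying each $\rho\in\Z/k$, we find that $h\mu$ is a $k$-cycle only for the following cyclic sequences of classes. Distinct letters denote distinct classes.

\begin{center}
\begin{tabular}{c|l|l}
$k$ & block sizes & sequence\\ \hline
4 & $2,1,1$ & $abcb$\\
5 & $2,2,1$ & $aabcb$\\
6 & $4,1,1$ & $aabaac$\\
6 & $3,2,1$ & $aaabcb$, $ababac$\\
6 & $2,2,2$ & $aabccb$\\
6 & $2,1,2,1$ & $abacec$, with $a+c=b+e$\\
7 & $4,2,1$ & $aabcbaa$, $abacaba$, $abbcbba$\\
7 & $3,2,2$ & $abcccba$, $abcbcba$\\
7 & $2,2,2,1$ & $abcecba$, with $a+e=b+c$
\end{tabular}
\end{center}

\setcounter{case}{0}
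\begin{case}
The sequences $abcb$, $aabcb$ and $aaabcb$.
\end{case}
Here $h\mu$ translates the block $a$ by $\pm1$. So a link of class $a$, closed up through the 1-handle, is a simple curve $g'$ that crosses $w$ once. We have $w=(g')^{k-2}\lambda g'\lambda'g'\lambda$, where $\lambda=b-a$ and $\lambda'=c-a$ form a basis of $\Lambda$. The boundary of a neighborhood of $g'\cup w$ is a separating meridian of $H$ that represents $[g',\lambda g'\lambda'g'\lambda]$. This contradicts Lemma~\ref{magic}.

\begin{case}
The other sequences with $k=6$.
\end{case}
For $aabaac$ and $ababac$, the relation $w=1$ says that $U^2$ or $U^3$ lies in $\Lambda$, for a word $U$ of length $3$ or $2$ respectively. Then $U\in\Lambda$ in $\pi_1(M)$, which is a shorter relation.

For $abacec$, the heights add up to zero along $w$, so the heights of $a$ and $c$ add up to zero. Then $m$ divides $2\omega(g)$, which is false.

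For $aabccb$, the two crossings fixed by $\iota$ have the same level, so we are in case (c) of Lemma~\ref{poly}. Up to symmetry the heights of $a,b,c$ are $1,1,-2$, and $\beta=b-a$. By \eqref{frieze},
\[
(ab-1)^2-b^2=(cb-1)^2-b^2=\pm1.
\]
Put $\sigma=1/b$ and $\delta=(a-c)/2$. Since $a\neq c$, we get $a=\sigma+\delta$, $c=\sigma-\delta$ and $\delta^2=1\pm\sigma^2$. With $s=|\sigma|\leq1$ we have
\[
4<|\beta|\leq 1/s+s+\sqrt{1+s^2}.
\]
It follows that $s<0.4$ and $|\beta|<1.6/s$. Also $|\delta|>0.91$, and $\arg\delta$ is within $5^\circ$ of $0$ modulo $\pi$.

From $|\sigma\pm\delta|\geq1$ we get $|\operatorname{Re}(\sigma\bar\delta)|\leq s^2$. So $\arg(\sigma\bar\delta)$ is within $27^\circ$ of $\pm90^\circ$, and $\arg(\sigma\delta)$ is within $37^\circ$ of the same value. Since $\beta$ and $2\delta$ form a basis of $\Lambda$,
\[
\area=2\,\bigl|\operatorname{Im}(\sigma\delta)/s^2+\operatorname{Im}(\sigma\bar\delta)\bigr|
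\geq\frac{2(0.91)\cos37^\circ}{s}>\frac{1.44}{s}>0.9\,|\beta|.
\]
This contradicts \eqref{cusp}.

\begin{case}
$k=7$.
\end{case}
Now $m=7$, and the levels are $0,2,3,4,5,6,8$. Each sequence in the table starts at the crossing fixed by $\iota$, which has level $4$. Up to an overall sign, the heights of the first four links are
\[
(1,1,-6,8),\qquad(2,2,-5,2)\qquad\text{or}\qquad(-4,3,3,-4),
\]
according as $\omega(g)\equiv\pm1,\pm2,\pm3\pmod7$. The only sequences compatible with these heights are $aabcbaa$, $abcbcba$ and $abbcbba$.

The first has the form $w=U^5V$ with $U,V$ of lengths $1,2$. The second has the form $w=U^3V$ with $U,V$ of lengths $2,1$. In both cases $[U,V]$ is a nontrivial relation of length at most $6$, contradicting $k=7$.

For $abbcbba$ the classes $a$ and $c$ have equal height, so $c-a=\pm\beta$. Put $e=E(b,b)=b^2-1$. By \eqref{frieze}, $E(b,b,c,b,b)=\ve$ and $E(b,b,c,b)=\ve a$, that is,
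\[
ce^2-2be=\ve\qquad\text{and}\qquad ceb-b^2-e=\ve a.
\]
So $e\neq0$, which gives $|e|\geq1$ and $|b/e|\leq\sqrt2$. Solving, we find $c=\ve/e^2+2b/e$ and $a=b/e+\ve$. Hence $|\beta|=|c-a|\leq2+\sqrt2<4$, contradicting \eqref{cusp}.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}\label{proofs}

Suppose $(M,\alpha,\beta)$ is a counterexample. By Lemma~\ref{known}(a) and Proposition~\ref{semiprop}, it satisfies the assumptions of \S\ref{bundles}. By Proposition~\ref{order}, $\phi_*$ has order $3$, $4$ or $6$. The case $\Delta=6$ is excluded by Proposition~\ref{cyclic} and Lemmas~\ref{r3}, \ref{r2} and \ref{r1}. The cases $\Delta\geq7$ are excluded by Lemma~\ref{noloops}.\qed

\begin{proof}[Proof of Corollary~\ref{maincor}]
Suppose $M$ is not one of Gordon's manifolds. If $M(\beta)$ is toroidal, then $M(\alpha)$ is not toroidal by \cite{gordon}, not reducible by \cite{oh,wu2}, and not Seifert fibered by Theorem~\ref{main}. So both fillings are atoroidal.

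Suppose $M(\beta)$ is not small Seifert. Then it is reducible and is not $S^1\times S^2$, so $\beta$ is the slope of an essential planar surface $F$ which is not a fiber. By \cite{gl}, $M(\alpha)$ is irreducible, hence small Seifert. If $F$ is not a semi-fiber then $\Delta\leq4$ by \cite{bcsz} (see \cite[\S1]{bgz2}). If $F$ is a semi-fiber then $\pi_1(M(\alpha))$ is finite by Proposition~\ref{semiprop}, and $\Delta\leq1$ by \cite{bgzfinite}. Both contradict $\Delta\geq6$. The same argument applies with $\alpha$ and $\beta$ exchanged.
\end{proof}

\end{document}
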